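\documentclass[a4paper,12pt,reqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{property}[thm]{Property}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assump}[thm]{Assumption}
\newtheorem{notat}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ha}{\mathcal H}
\newcommand{\J}{\mathcal J_k}
\newcommand{\Jl}{\underline J}
\newcommand{\Ju}{\overline J}
\newcommand{\En}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\X}{\mathfrak X}
\newcommand{\Ex}{\mathbf E}
\newcommand{\Pb}{\mathbf P}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\LIP}{LIP}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title{\sc A Coarea Formula for Lipschitz Mappings of Metric Measure Spaces}
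\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the coarea formula for all $\R^k$-valued Lipschitz mappings
of a geodesic doubling space that supports a Poincar\'e inequality.
No rectifiability, group structure or regularity of the level sets is
assumed. In an arbitrary metric space of locally finite Hausdorff
measure, we show that Eilenberg's coarea inequality can be reversed,
and becomes an identity with an explicit coarea factor, wherever the
measure has $k$ Alberti representations independent with respect to the
mapping. The main tool is a diffusion that runs along the curves of
these representations. The value of the mapping at its endpoint obeys a
Gaussian upper bound at all small scales simultaneously.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the identity
\begin{equation}\label{coarea}
\int_E\J(\varphi,x)\,d\mu(x)=\int_{\R^k}\Ha^{-k}\bigl(E\cap\varphi^{-1}(y)\bigr)\,dy
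\end{equation}
for a Lipschitz mapping $\varphi\colon X\to\R^k$ of a metric measure
space $(X,d,\mu)$ that need not be rectifiable. Here $\Ha^{-k}$ is the
Hausdorff measure of codimension $k$, which is $\Ha^{s-k}$ when
$\mu=\Ha^s$. The coarea factor $\J(\varphi,x)$ depends only on the
first-order behavior of $\varphi$ at $x$.

For $X=\R^n$, formula \eqref{coarea} is Federer's theorem \cite{F}.
Ambrosio and Kirchheim \cite{AK} extended it to rectifiable metric
spaces, and Karmanova \cite{Ka} allowed metric targets. In a general
metric space one has Eilenberg's inequality (see \cite{EH})
\[
\int_{\R^k}\Ha^{s-k}\bigl(E\cap\varphi^{-1}(y)\bigr)\,dy\le C\LIP(\varphi)^k\,\Ha^s(E),
\]
but it does not tell whether the left side is ever positive.

Work on non-rectifiable spaces has concentrated on sub-Riemannian
geometry. Karmanova and Vodopyanov \cite{KV} proved a coarea formula for
sufficiently smooth contact mappings of Carnot--Carath\'eodory spaces by
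reducing it to the Riemannian one. For Lipschitz mappings of Carnot
groups, Magnani proved the inequality ``$\ge$'' in \eqref{coarea}
\cite{M02}. He obtained equality for real-valued functions \cite{M05}
and for mappings $\mathbb H^n\to\R^k$ of Heisenberg groups with $k\le n$
\cite{M11}. Further results need extra hypotheses on the differential or
on the level sets \cite{MST,JNV,Co}. The case of Lipschitz mappings
$\mathbb H^n\to\R^{2n}$ was settled only in 2026, by Antonelli and Young
\cite{AY}.

The problem makes sense in much greater generality. Cheeger \cite{Ch}
showed that Lipschitz functions are differentiable almost everywhere on
every \emph{PI space}, that is, every complete doubling space supporting
a $p$-Poincar\'e inequality for some $p$. For $k=1$, the theory of
perimeter gives a coarea formula on such spaces up to bounded factors
\cite{Am,Mi}. For $k\ge2$, De Philippis, Marchese and Rindler \cite{DMR}
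used \cite{DR} to prove Cheeger's conjecture that a chart pushes $\mu$
forward to an absolutely continuous measure. Thus many level sets are
nonempty, but this gives no lower bound for their size. Bate and Weigt
\cite{BW} proved that $k$ independent Alberti representations of a
finite measure $\Ha^k$ force rectifiability. Together with \cite{AK},
this covers the case $s=k$ of zero-dimensional level sets.

Our aim is to treat every codimension, on all of these spaces at once.
We prove two results.

The first (Theorem~\ref{general}) holds in every complete separable
metric space on which $\Ha^s$ is locally finite. With constants that
depend only on $s$ and $k$,
\begin{equation}\label{twosided}
c\int_E\Jl(\varphi,x)\,d\Ha^s\le
\int_{\R^k}\Ha^{s-k}\bigl(E\cap\varphi^{-1}(y)\bigr)\,dy
\le C\int_E\Ju(\varphi,x)\,d\Ha^s .
\end{equation}
The lower Jacobian $\Jl$ is formed from the derivatives of $\varphi$
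along families of curve fragments, and the upper Jacobian $\Ju$ from all
difference quotients. Moreover, the identity \eqref{coarea} holds on the
set where $\Jl>0$.

The second (Theorem~\ref{main}) states that \eqref{coarea} holds for
every Lipschitz $\varphi$ and every Borel set $E$ in a geodesic PI
space, and also when $(X,d,\Ha^s)$ is any Lipschitz differentiability
space. The coarea factor is comparable to the Jacobian of the Cheeger
differential.

The upper bounds are metric versions of Magnani's inequality and follow
from a covering argument. The difficulty is the lower bound. A level set
may contain no curves and have no useful parametrization. Convergence of
blow-ups is not enough either, because small losses at infinitely many
scales can multiply to zero. Antonelli and Young control such losses in
$\mathbb H^n$ by square-summable estimates for affine approximation. A
general space has no affine functions, and we proceed differently.

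We build a reversible diffusion from the curve fragments and observe the
value of $\varphi$ at its endpoint. Let $\Sigma_t$ be the conditional
covariance of this value when time $t$ remains. In Section~3 we show
that the random fluctuations of $\Sigma_t/t$ are square-summable over
the scales. In Section~4 an explicit Bellman function turns this into a
Gaussian bound for the probability of hitting a target set which is
enlarged, scale after scale, as the path is revealed. A cover of the
level sets produces such a target, so the cover cannot be too
economical. Section~5 derives the lower bounds, Section~6 the upper
bounds, and Section~7 combines them.

Several ingredients have precedents. Square-summability as a criterion
for absolute continuity goes back, for elliptic measure, to \cite{FKP}.
Conditional covariance processes are used to compare laws with Gaussians
in \cite{EMZ}. We use an estimate of Kipnis and Varadhan \cite{KiV} and
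a version of Takeda's inequality \cite{Ta}. Absolute continuity of the
image measure for Dirichlet forms, conjectured by Bouleau and Hirsch,
was proved in \cite{EM}. Theorem~\ref{cover} may be viewed as a
refinement of \cite{DMR,EM} that also controls the fibers, and its proof
uses neither paper.

We close with three particular cases. If $\varphi\colon U\to\R^n$ is a
Cheeger chart of a geodesic PI space, then $\mathcal J_n>0$ almost
everywhere on $U$, and
\[
\mu(E)=\int_{\R^n}dy\int_{E\cap\varphi^{-1}(y)}
\frac{d\Ha^{-n}(x)}{\mathcal J_n(\varphi,x)},\qquad E\subset U .
\]
So the conditional measures in Cheeger's conjecture are weighted
Hausdorff measures. On a sub-Riemannian manifold with a smooth volume,
equiregular or not, \eqref{coarea} holds with a factor locally
comparable to
\[
\sqrt{\det\bigl(\langle\nabla_H\varphi_a,\nabla_H\varphi_b\rangle\bigr)_{a,b=1}^k}.
\]
On a Carnot group, $\J$ is Magnani's coarea factor of the Pansu
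differential, and we recover the theorem of \cite{AY}. Our target is
always Euclidean; the non-commutative targets allowed in \cite{KV} are
not treated here.

\section{Preliminaries}

We write $\LIP(g)$ for the Lipschitz constant of $g$, and
$\Lip g(x)=\limsup_{x'\to x}|g(x')-g(x)|/d(x,x')$. Lebesgue measure on
$\R^k$ is $|\cdot|$, and $\omega_k$ is the volume of the unit ball.
Hausdorff measures carry no normalizing constant.

\begin{assump}\label{setting}
The space $(X,d)$ is complete and separable, $\varphi\colon X\to\R^k$ is
Lipschitz, and one of the following holds.

{\bf (H)} The measure $\mu=\Ha^s$, where $s\ge k$, is locally finite. A
\emph{cell} is a nonempty open set $S$ together with a number $r(S)>0$
such that $\operatorname{diam}S\le r(S)$. We put $\zeta(S)=r(S)^s$.

{\bf (D)} The measure $\mu$ is doubling, and
$\mu(B(x,(1+\beta)r))/\mu(B(x,r))\to1$ as $\beta\to0$, uniformly in $x$
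and $r$. A \emph{cell} is an open ball $S$ together with its radius
$r(S)$. We put $\zeta(S)=\mu(S)$.
\end{assump}

The second condition in (D) holds for every doubling measure on a length
space \cite{Bu}. Constants $c,C>0$ depend only on $k$ and on $s$ or the
doubling constant. In both cases the $\beta r(S)$-neighborhood of a cell
$S$ lies in a cell $S^\beta$ with
\[
r(S)\le r(S^\beta)\le(1+2\beta)r(S),\qquad
\zeta(S^\beta)\le q(\beta)\zeta(S),\qquad\lim_{\beta\to0}q(\beta)=1,
\]
and $q(\beta)\le C$ for $\beta\le10$. We write $S\to x$ if $x\in S$ and
$r(S)\to0$.

\begin{defn}
Let $\Ha^{-k}_\rho(E)$ be the infimum of $\sum_i\zeta(S_i)/r(S_i)^k$ over
covers of $E$ by cells with $r(S_i)\le\rho$. Put
$\Ha^{-k}=\lim_{\rho\to0}\Ha^{-k}_\rho$. In case (H) this is $\Ha^{s-k}$.
\end{defn}

The following standard facts are consequences of the $5r$-covering
lemma; see also \cite[2.10.19]{F}.

\begin{property}\label{density}
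{\bf (a)} For $\mu$-almost every $x$ we have
$c\le\limsup_{S\to x}\mu(S)/\zeta(S)\le C$.

{\bf (b)} Let a Borel set $F\subset X$ be isometrically contained in a
metric space that carries a finite Borel measure $\sigma$ with
$\sigma(F)=0$. Then $\sigma(B(x,3r(S)))=o(\zeta(S))$ as $S\to x$, for
$\mu$-almost every $x\in F$.

{\bf (c)} Let $\mu(F)<\infty$, and let every point of $F$ lie in
arbitrarily small cells of a given family. For each $\rho>0$ the family
contains disjoint cells $S_i$ with $r(S_i)\le\rho$ and
$\sum_i\zeta(S_i)\ge c\mu(F)$.
\end{property}

\begin{defn}\label{factor}
For a cell $S$ and $\delta>0$ put
\[
\Theta_\delta(S)=\sup_{y\in\R^k}
\frac{\mu\bigl(S\cap\varphi^{-1}(B(y,\delta r(S)))\bigr)}{\omega_k\delta^k\zeta(S)},
\qquad
\Theta(x)=\sup_{\delta>0}\,\limsup_{S\to x}\Theta_\delta(S).
\]
The \emph{coarea factor} is $\J(\varphi,x)=1/\Theta(x)$.
\end{defn}

We have $\Theta_\delta\le(\delta'/\delta)^k\Theta_{\delta'}$ for
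$\delta<\delta'$, so rational $\delta$ suffice. Since cells are open,
$\Theta$ is a Borel function. Enlarging $\delta$ slightly also shows that
\begin{equation}\label{germ}
\J(\varphi,x)=\J(\psi,x)\quad\text{if}\quad
\varphi(x')-\psi(x')=\text{const}+o(d(x,x')).
\end{equation}

\begin{defn}
The \emph{upper Jacobian} $\Ju(\varphi,x)$ is the Lebesgue measure of
the symmetric convex set
\[
Q(x)=\{z\in\R^k: e\cdot z\le\Lip(e\cdot\varphi)(x)\text{ for all }e\in\R^k\}.
\]
\end{defn}

\begin{defn}
A \emph{fragment} is a $1$-Lipschitz map $\gamma$ from a nonempty
compact subset of $[0,1]$ to $X$. We metrize the set of fragments by the
Hausdorff distance between graphs. For a finite Borel measure $\pi$ on
this set, let $m_\pi$ be the image of $dt\,d\pi(\gamma)$ under
$(\gamma,t)\mapsto\gamma(t)$. Let $w_\pi$ be the density of the
$\mu$-absolutely continuous part of $m_\pi$. For a Lipschitz $g$, let
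$D_\pi g(x)$ be the conditional mean of $(g\circ\gamma)'(t)$ given
$\gamma(t)=x$ if $w_\pi(x)>0$, and zero otherwise. The \emph{lower
Jacobian} is
\[
\Jl(\varphi,\cdot)=\esssup_{\pi_1,\dots,\pi_k}
\bigl|\det(D_{\pi_1}\varphi,\dots,D_{\pi_k}\varphi)\bigr| .
\]
\end{defn}

In particular, $\Jl>0$ almost everywhere on a set on which $\mu$ has $k$
Alberti representations that are $\varphi$-independent in the sense of
\cite{Ba}.

A \emph{Lipschitz differentiability space} is covered, up to a null set,
by countably many Borel sets $U$ with Lipschitz charts
$\chi\colon X\to\R^n$ that have the following property. Every Lipschitz
$g$ has, at almost every $x\in U$, a unique linear map $Dg(x)$ with
\[
g(x')-g(x)=Dg(x)(\chi(x')-\chi(x))+o(d(x,x')).
\]

\begin{thm}[\cite{Ch}; \cite{Ba,Sc,CKS}]\label{known}
Every PI space is a Lipschitz differentiability space. In a Lipschitz
differentiability space, every Lipschitz function $g$ satisfies
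$\esssup_\pi D_\pi g=\Lip g$ almost everywhere.
\end{thm}

The second assertion is usually stated as the existence, for each
$\sigma<1$, of Alberti representations by almost isometric fragments
with $g$-speed at least $\sigma\Lip g$. It is used only in
Theorem~\ref{main}.

\begin{notat}
Let $\nu(E)$ and $\nu_\rho(E)$ be the upper integrals over $\R^k$ of
$\Ha^{-k}(E\cap\varphi^{-1}(y))$ and
$\Ha^{-k}_\rho(E\cap\varphi^{-1}(y))$. Then $\nu_\rho$ is countably
subadditive, and $\nu_\rho(E)\uparrow\nu(E)$ as $\rho\downarrow0$.
\end{notat}

\begin{lem}\label{nu}
For a Borel set $E$ the integrand of $\nu(E)$ is Lebesgue measurable,
and $\nu=h\mu$ with a bounded Borel function $h$. Given a compact set
$K$ and $\rho>0$, there are finitely many cells $S_i$ meeting $K$, with
$r_i=r(S_i)\le\rho$, and open sets $O_i\subset\R^k$ such that
\begin{equation}\label{econ}
K\subset\bigcup_i S_i\cap\varphi^{-1}(O_i),\qquad
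\sum_i|O_i|\,\frac{\zeta(S_i)}{r_i^k}\le\nu(K)+\rho .
\end{equation}
\end{lem}

\begin{proof}
A cell with $r(S)\le\rho$ satisfies
$\nu_\rho(S)\le C\LIP(\varphi)^k\zeta(S)$. Hence
$\nu\le C\LIP(\varphi)^k\mu$.

For compact $K$, a finite cover of $K\cap\varphi^{-1}(y)$ by cells also
covers $K\cap\varphi^{-1}(y')$ for $y'$ near $y$. So
$f(y)=\Ha^{-k}_\rho(K\cap\varphi^{-1}(y))$ is bounded and upper
semicontinuous. Every Borel set is $\sigma$-compact up to a $\mu$-null
set, and the first assertion follows.

On a closed cube containing $\varphi(K)$ choose a continuous $\bar f>f$
with $\int\bar f<\int f+\rho/2$. Subdivide the cube so finely that each
closed subcube has a neighborhood over which one finite family of cells
covers all the fibers in $K$, at a cost less than the minimum of
$\bar f$ on the subcube. Pair each cell of this family with a slightly
larger open cube. This gives \eqref{econ}.
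\end{proof}

\section{Properties of the Diffusion}

Sections~3 and~4 do not use Assumption~\ref{setting}. They use the
following one instead.

\begin{assump}\label{curves}
The metric space $\X$ is compact, and $\varphi\colon\X\to\R^k$ is
Lipschitz. We are given a probability measure $\pi$ on the $1$-Lipschitz
curves $[0,1]\to\X$, and the measure $m=m_\pi$ has full support.
\end{assump}

For Lipschitz functions $u,v$ on $\X$, let $\Gamma(u,v)(x)$ be the
conditional mean of $(u\circ\gamma)'(t)(v\circ\gamma)'(t)$ given
$\gamma(t)=x$. Put $\En(u,v)=\int\Gamma(u,v)\,dm$. We abbreviate
$\Gamma(u)=\Gamma(u,u)$ and $\En(u)=\En(u,u)$, and note that
$\Gamma(u)\le\LIP(u)^2$.

The form $\En$ is closable in $L^2(m)$, because $d/dt$ is a closed
operator in $L^2(dt\,d\pi)$. Its closure is a regular, strongly local,
conservative Dirichlet form with carr\'e du champ $\Gamma$. Denote its
domain by $\D$ and its generator by $L$, and put
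\[
t_j=2^{-j},\qquad G_j=(1-t_jL)^{-1}.
\]
Integrals and norms of functions on $\X$ are taken with respect to $m$.

The form generates a stationary reversible diffusion with continuous
paths and invariant law $m$. We run it for one unit of time and label
its position $x_t$ by the \emph{remaining} time $t$. Thus $t$ decreases
from $1$ to $0$, the endpoint is $x_0$, and the $\sigma$-algebra $\F_t$
of the path observed so far grows as $t$ decreases. We use three
standard facts.

\begin{property}[{\cite[Chapter 5]{FOT}, \cite{Kr}}]\label{facts}
{\bf (a)} All martingales of this filtration are continuous. If $u$ is
in the domain of $L$, then $u(x_t)-\int_t^1Lu(x_{t'})\,dt'$ is a
martingale, and its bracket grows at the rate $2\Gamma(u)(x_t)$.

{\bf (b)} For $u\in\D$ and $p\ge1$,
\[
\Ex|u(x_t)-u(x_{t'})|^{2p}\le C_p|t-t'|^p\int\Gamma(u)^p .
\]

{\bf (c)} For $f\in L^1(m)$ we have $G_jf\to f$ almost everywhere.
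\end{property}

Part (b) is the Lyons--Zheng decomposition combined with the
Burkholder--Davis--Gundy inequality. Part (c) is the local ergodic
theorem.

No pointwise bounds for the heat kernel are available here. The next
lemma takes their place.

\begin{lem}\label{resolvent}
Let $g\colon\X\to\R$ be $1$-Lipschitz. Put $z_j=G_jg$, $R_j=z_j-g$,
$a_j=\Gamma(z_j)$ and $\alpha_j=G_ja_j$. Then $\alpha_j\in\D$,
$\alpha_j\to\Gamma(g)$ almost everywhere, and the numbers
\[
\xi_j^2=t_j^{-1}\|R_j\|_2^2+t_j^{-2}\|R_j\|_4^4
+\|(\alpha_j-1)_+\|_2^2+t_j\En(\alpha_j)
\]
have a finite sum.
\end{lem}

\begin{proof}
{\bf Step I.} The functions $z_j$ and $R_j$ are bounded, and
$Lz_j=R_j/t_j$. Put $W=R_j^2+R_{j+1}^2$ and
$\epsilon_j^2=t_j^{-1}\int W$. Since
$\sum_jt_j\lambda^2/(1+t_j\lambda)^2\le C\lambda$ for $\lambda\ge0$, the
spectral theorem gives $\sum_j\epsilon_j^2\le C\En(g)\le C$.

For $i=j,j+1$ and $u\in\D$ we have
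\[
t_i^{-1}\int R_iu+\En(R_i,u)=-\En(g,u).
\]
Take $u=WR_i$ and add the two equations. With
$V=\Gamma(R_j)+\Gamma(R_{j+1})$, the bound $\Gamma(g)\le1$ yields
\[
t_j^{-1}\int W^2+\int WV+\tfrac12\En(W)\le C\int WV^{1/2}.
\]
Absorb the right side and use $a_i\le2+2\Gamma(R_i)$. We obtain
\begin{equation}\label{cacc}
\int W^2\le Ct_j^2\epsilon_j^2,\qquad
\int W(a_j+a_{j+1})\le Ct_j\epsilon_j^2 .
\end{equation}

{\bf Step II.} From $g=z_j-R_j$ we get $a_j\le1+2\Gamma(z_j,R_j)$. For
bounded $u\in\D$ with $u\ge0$,
\[
\int u\,\Gamma(z_j,R_j)=-t_j^{-1}\int uR_j^2-\int R_j\Gamma(z_j,u).
\]
By \eqref{cacc} and monotone convergence,
\begin{equation}\label{form}
\int ua_j\le\int u+C\epsilon_j\bigl(t_j\En(u)\bigr)^{1/2}
\qquad\text{for all }0\le u\in\D .
\end{equation}
So $a_j$ defines a bounded functional on $\D$. Therefore
$0\le\alpha_j\in\D$, and
\[
I_j:=\int\alpha_ja_j=\|\alpha_j\|_2^2+t_j\En(\alpha_j)
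=\max_{u\in\D}\Bigl(2\int ua_j-\|u\|_2^2-t_j\En(u)\Bigr).
\]
Taking $u=\alpha_j$ in \eqref{form} shows that $\sup_jI_j<\infty$. Next
take $u=G_jv$ with $v=(\alpha_j-1)_+$. Since
$t_j\En(G_jv)\le\|v\|_2^2$, we find
\begin{equation}\label{alpha}
\|(\alpha_j-1)_+\|_2\le C\epsilon_j .
\end{equation}

{\bf Step III.} We have
$a_j-a_{j+1}=\Gamma(R_j-R_{j+1},z_j+z_{j+1})$. Integration by parts gives
\begin{equation}\label{incr}
\int u(a_j-a_{j+1})=\ell_j(u)-\int ue_j ,
\end{equation}
where
\begin{gather*}
\ell_j(u)=-\int(R_j-R_{j+1})\,\Gamma(u,z_j+z_{j+1}),\\
e_j=(R_j-R_{j+1})\bigl(R_j/t_j+R_{j+1}/t_{j+1}\bigr).
\end{gather*}
By \eqref{cacc},
\[
|\ell_j(u)|\le C\epsilon_j\bigl(t_j\En(u)\bigr)^{1/2},\qquad
\|e_j\|_1\le C\epsilon_j^2,\qquad\|e_j\|_2\le C\epsilon_j .
\]
In particular, \eqref{incr} extends from bounded $u$ to all of $\D$. By
\eqref{alpha},
\[
\int\alpha_j|e_j|\le\|e_j\|_1+\|(\alpha_j-1)_+\|_2\|e_j\|_2\le C\epsilon_j^2 .
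\]
Now use $\alpha_j$ as a competitor in the maximum defining $I_{j+1}$:
\[
I_{j+1}\ge I_j+\tfrac12t_j\En(\alpha_j)-2\int\alpha_j(a_j-a_{j+1})
\ge I_j+\tfrac14t_j\En(\alpha_j)-C\epsilon_j^2 .
\]
The $I_j$ are bounded, so $\sum_jt_j\En(\alpha_j)<\infty$. Together with
\eqref{cacc} and \eqref{alpha}, this proves $\sum_j\xi_j^2<\infty$.

{\bf Step IV.} Since $z_j\to g$ in $\D$, we have $a_j\to\Gamma(g)$ in
$L^1$. Summing \eqref{incr} and applying $G_j$, we get
\[
\alpha_j=G_j\Gamma(g)-G_j\sum_{i\ge j}e_i+b_j,\qquad
\|b_j\|_2\le C\sum_{i\ge j}(t_i/t_j)^{1/2}\epsilon_i ,
\]
where $b_j$ is defined by $\int vb_j=\sum_{i\ge j}\ell_i(G_jv)$. The
norms $\|b_j\|_2$ are square-summable, so $b_j\to0$ almost everywhere.
For each fixed $n$, Property~\ref{facts}(c) gives
\[
\limsup_j|\alpha_j-\Gamma(g)|\le\sum_{i\ge n}|e_i|
\quad\text{almost everywhere}.
\]
The right side tends to zero in $L^1$ as $n\to\infty$.
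\end{proof}

\begin{notat}
Put $A=(\Gamma(\varphi_a,\varphi_b))_{a,b=1}^k$ and
\[
Z_t=\Ex[\varphi(x_0)\mid\F_t],\qquad
\Sigma_t=\operatorname{Cov}(\varphi(x_0)\mid\F_t).
\]
Let $\Lambda_t$ be the matrix bracket that the martingale $Z$ accumulates
during the remaining time $t$. Then $\Sigma_t=\Ex[\Lambda_t\mid\F_t]$.
Hence
\[
N_t=\Sigma_t+\Lambda_1-\Lambda_t=\Ex[\Lambda_1\mid\F_t]
\]
is a martingale, and $d\Sigma=dN-d\langle Z\rangle$ in the direction of
the filtration. By $\langle N\rangle$ we mean the sum of the brackets of
the entries of $N$.
\end{notat}

\begin{thm}\label{mart}
We have $\Ex\int_0^1t^{-2}\,d\langle N\rangle<\infty$. Almost surely,
\[
\frac{\Sigma_{t_j}}{2t_j}\to A(x_0),\qquad
\frac{Z_{t_j}-\varphi(x_{t_j})}{\sqrt{t_j}}\to0,\qquad
\liminf_{t\to0}\frac{\lambda_{\min}(\Sigma_t)}t\ge\lambda_{\min}(A(x_0)).
\]
\end{thm}

\begin{proof}
{\bf Step I.} Suppose first that $\varphi=g$ is a $1$-Lipschitz scalar
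function. Fix $j$, put $t=t_j$, and let
$\Lambda'=2\int_0^ta_j(x_{t'})\,dt'$. We claim that
\begin{equation}\label{kv}
\|\Lambda'-2t\alpha_j(x_t)\|_{L^2(\Pb)}\le Ct\xi_j .
\end{equation}
Let $f=e^{\delta L}a_j$ and $u=e^{\delta L}\alpha_j$, so that $f=u-tLu$.
By Property~\ref{facts}(a),
\[
\int_0^tf(x_{t'})\,dt'-tu(x_t)=\int_0^t\bigl(u(x_{t'})-u(x_t)\bigr)\,dt'
-t\bigl(u(x_0)-u(x_t)-M\bigr),
\]
where $\Ex M^2=2t\En(u)$. By Property~\ref{facts}(b), the right side has
$L^2$ norm at most $Ct^{3/2}\En(\alpha_j)^{1/2}\le Ct\xi_j$. As
$\delta\to0$ the left side converges in $L^1(\Pb)$, by stationarity.
Fatou's lemma gives \eqref{kv}.

{\bf Step II.} Apply Property~\ref{facts}(a) to $z_j$ and recall that
$g=z_j-R_j$. We get
\[
g(x_0)-z_j(x_t)=M'+Y,\qquad Y=\frac1t\int_0^tR_j(x_{t'})\,dt'-R_j(x_0),
\]
where $M'$ is a martingale increment with bracket $\Lambda'$. Let
$\Lambda''$ be the bracket of the martingale with terminal value $Y$
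over the same time interval. The Kunita--Watanabe inequality gives
\[
|\Lambda_t-\Lambda'|\le\Lambda''+2(\Lambda'\Lambda'')^{1/2}.
\]
By the Burkholder--Davis--Gundy and Doob inequalities,
\[
\Ex\Lambda''\le C\|R_j\|_2^2\le Ct\xi_j^2,\qquad
\Ex(\Lambda'')^2\le C\|R_j\|_4^4\le Ct^2\xi_j^2 .
\]
By \eqref{kv} and the definition of $\xi_j$ we also have
$\|(\Lambda'-2t)_+\|_{L^2(\Pb)}\le Ct\xi_j$. Hence
\[
\Ex\Lambda'\Lambda''\le2t\,\Ex\Lambda''+\Ex(\Lambda'-2t)_+\Lambda''\le Ct^2\xi_j^2 .
\]
It follows that
\begin{equation}\label{bracket}
\Ex\bigl|\Lambda_{t_j}-2t_j\alpha_j(x_{t_j})\bigr|^2\le Ct_j^2\xi_j^2 .
\end{equation}

{\bf Step III.} Conditional expectation is the best approximation in
$L^2$, so \eqref{bracket} implies
$\Ex|\Lambda_{t_j}-\Sigma_{t_j}|^2\le Ct_j^2\xi_j^2$. Since
$N_0-N_t=\Lambda_t-\Sigma_t$, summing over dyadic intervals proves the
first assertion.

Next, $\Ex|\alpha_j(x_{t_j})-\alpha_j(x_0)|^2\le C\xi_j^2$ by
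Property~\ref{facts}(b), and $\alpha_j(x_0)\to\Gamma(g)(x_0)$ almost
surely. Therefore both $\Lambda_{t_j}/2t_j$ and $\Sigma_{t_j}/2t_j$
converge to $\Gamma(g)(x_0)$ almost surely. The spectral theorem gives
\[
\Ex|Z_{t_j}-g(x_{t_j})|^2=\|e^{t_jL}g-g\|_2^2\le4\|R_j\|_2^2\le4t_j\xi_j^2,
\]
which proves the second limit. By polarization, all these conclusions
hold for vector-valued $\varphi$.

{\bf Step IV.} Put $V_n=\inf_{i\ge n}\lambda_{\min}(\Lambda_{t_i}/2t_i)$.
If $t_{j+1}\le t\le t_j$ and $j\ge n$, then
$\Lambda_t\ge\Lambda_{t_{j+1}}\ge tV_nI$. Hence
$\lambda_{\min}(\Sigma_t)\ge t\,\Ex[V_n\mid\F_t]$. As $t\to0$, the
conditional expectation tends to $V_n$ almost surely. Finally,
$V_n\to\lambda_{\min}(A(x_0))$.
\end{proof}

\section{Coverings of Level Sets}

Let $H_\Sigma$ denote convolution with the centered Gaussian density of
covariance $\Sigma>0$ on $\R^k$. Fix $\eta\in(0,1]$, and put
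$b(w)=w+\eta w(1-w)$. For a Borel function $u\colon\R^k\to[0,1]$ define
\[
\Phi_u(z,\Sigma)=H_{\Sigma/2}\bigl[b(H_{\Sigma/2}u)\bigr](z).
\]
This function is smooth in $(z,\Sigma)$. On $[0,1]$ we have
$w\le b(w)\le1$ and $0\le b'\le1+\eta$. Consequently,
\begin{equation}\label{phi}
H_\Sigma u\le\Phi_u\le1,\qquad
\Phi_{u'}-\Phi_u\le(1+\eta)H_\Sigma(u'-u)\quad\text{if }u\le u'.
\end{equation}
For a vector $p$ and a symmetric matrix $M$, let $\partial_p$ and
$\partial_M$ be the directional derivatives in $z$ and in $\Sigma$.

\begin{lem}\label{bellman}
For all $u$, $p$ and $M$,
\[
\Bigl(\tfrac12\partial_p^2+\partial_p\partial_M+\tfrac12\partial_M^2
-\partial_{pp^T}\Bigr)\Phi_u
\le\frac C\eta\,\bigl|\Sigma^{-1/2}M\Sigma^{-1/2}\bigr|^2 .
\]
\end{lem}

\begin{proof}
After a linear change of variables we may assume $\Sigma=I$. Write
$H=H_{I/2}$, $w=Hu$, $\Delta_M=\sum M_{ab}\partial_a\partial_b$ and
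$\mathsf G^2=H[(\partial_pw)^2](z)$. The derivatives of $w$ of each fixed
order are bounded independently of $u$. The heat equation gives
\begin{equation}\label{dM}
\partial_M\Phi_u=\tfrac14\Delta_MH[b(w)]+\tfrac14H[b'(w)\Delta_Mw].
\end{equation}
Take $M=pp^T$ and use
$b'(w)\partial_p^2w=\partial_p^2b(w)+2\eta(\partial_pw)^2$. This gives
\[
\tfrac12\partial_p^2\Phi_u-\partial_{pp^T}\Phi_u=-\tfrac\eta2\mathsf G^2 .
\]
Differentiating \eqref{dM} in $z$, we get
\[
4\,\partial_p\partial_M\Phi_u=\Delta_MH[b'(w)\partial_pw]
-2\eta H[\partial_pw\,\Delta_Mw]+H[b'(w)\Delta_M\partial_pw].
\]
Integrate by parts twice in the last term. Each term then becomes the
Gaussian average of $\partial_pw(z')$ times a function bounded by
$C|M|(1+|z'-z|^2)$. By the Cauchy--Schwarz inequality,
$|\partial_p\partial_M\Phi_u|\le C|M|\mathsf G$. Also
$|\partial_M^2\Phi_u|\le C|M|^2$. The expression in the lemma is thus at
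most $-\frac\eta2\mathsf G^2+C|M|\mathsf G+C|M|^2\le C|M|^2/\eta$.
\end{proof}

The next theorem is the main estimate of the paper. The numbers $r_i$ in
it may lie on any number of different scales, and the error term does
not depend on how many.

\begin{thm}\label{cover}
For every positive definite matrix $\bar A$ and every $\eta\in(0,1]$
there is $\kappa>0$ with the following property. Let $K\subset\X$ be a
Borel set on which $\|A-\bar A\|<\kappa$. Then there is a function
$\varepsilon(\rho)$, tending to zero as $\rho\to0$, such that
\begin{equation}\label{covineq}
m(K)\le\sum_i|O_i|\Bigl((1+\eta)^2D_i+
\frac{C\tau\,m(U_i)}{\beta^{2k+2}r_i^k\sqrt{\det\bar A}}\Bigr)+\varepsilon(\rho)
\end{equation}
for every finite cover $K\subset\bigcup_iF_i\cap\varphi^{-1}(O_i)$ with
$F_i\subset\X$ nonempty and $O_i\subset\R^k$ open, all
$0<r_i\le\rho\le1$, and all $\beta,\tau\in(0,1]$. Here $U_i$ is the open
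$\beta r_i$-neighborhood of $F_i$, and $D_i$ is either of the numbers
\begin{equation}\label{Di}
\frac{C\,m(U_i)}{(\sqrt\tau\,r_i)^k\sqrt{\det\bar A}},\qquad
\sup_{y\in\R^k}\frac{m\bigl(U_i\cap\varphi^{-1}(B(y,\delta_i))\bigr)}{\omega_k\delta_i^k},
\end{equation}
with any $0<\delta_i\le\kappa\sqrt\tau\,r_i/2$.
\end{thm}

\begin{proof}
{\bf Step I.} Let $g^*(z)$ be the supremum of the centered Gaussian
densities of covariance $2A'$ at $z'$, over $\|A'-\bar A\|\le\kappa$ and
$|z'-z|\le2\kappa$. Put $\lambda_0=\lambda_{\min}(\bar A)/2$. Choose
$\kappa<\lambda_0$ so small that
\[
\int g^*\le1+\eta,\qquad\sup g^*\le C(\det\bar A)^{-1/2}.
\]
Let $n$ be the largest integer with $t_n\ge\rho^2$. Start observing the
diffusion when time $t_n$ remains. Stop at the first moment $T$ at which
either $\lambda_{\min}(\Sigma_t)\le\lambda_0t$, or $t$ equals some $t_j$
and one of the inequalities
\begin{equation}\label{good}
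\|\Sigma_t/2t-\bar A\|<\kappa,\qquad|Z_t-\varphi(x_t)|<\kappa\sqrt t
\end{equation}
fails. Put $T=0$ if this never happens for $t>0$. By Theorem~\ref{mart},
\[
\varepsilon(\rho):=\Pb(x_0\in K,\ T>0)
+\frac C{\eta\lambda_0^2}\,\Ex\int_0^{t_n}\frac{d\langle N\rangle}{t^2}
\longrightarrow0\qquad\text{as }\rho\to0 .
\]

{\bf Step II.} We describe when each set $O_i$ is added to the target.
We may assume that the $F_i$ are closed. Let $j_i\ge n$ be determined by
$\tau r_i^2/2<t_{j_i}\le\tau r_i^2$. For $l\ge0$ let $U_{i,l}$ be the open
neighborhood of $F_i$ of radius $2^{-l/4}\beta r_i$, so that
$U_{i,0}=U_i$. We \emph{insert} $O_i$ at the first of the moments
$t=t_{j_i+l}$, $l=0,1,\dots$, at which $x_t\in U_{i,l}$, provided that
$T<t$.

Late insertions are rare. For $l\ge1$ take a function $u$ that equals
$0$ on $U_{i,l}$ and $1$ outside $U_{i,l-1}$, with
$\LIP(u)\le C2^{l/4}/(\beta r_i)$. Then $\Gamma(u)=0$ almost everywhere
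outside $U_i$. Insertion at stage $l$ forces $u$ to change by $1$ along
the path within time $t_{j_i+l}$. By Property~\ref{facts}(b) with
$p=k+1$,
\begin{equation}\label{late}
\Pb(O_i\text{ is inserted at stage }l)\le
C\bigl(\tau\beta^{-2}2^{-l/2}\bigr)^{k+1}m(U_i).
\end{equation}
The same argument shows that
$\Pb(x_0\in F_i,\ x_{t_{j_i+l}}\notin U_{i,l})\to0$ as $l\to\infty$. So
on the event $\{x_0\in F_i,\ T=0\}$, the set $O_i$ is almost surely
inserted.

{\bf Step III.} Let $u_t$ be the indicator of the union of the sets
inserted so far. It is adapted and takes finitely many values. Consider
the process $\Phi_t=\Phi_{u_t}(Z_t,\Sigma_t)$, stopped at $T$ and equal
to zero before the first insertion.

Between insertions we apply It\^o's formula, with
$d\Sigma=dN-d\langle Z\rangle$. The bracket of the pair $(Z,N)$ has a
positive semidefinite density, which is a sum of rank-one terms
$(p,M)\otimes(p,M)$. Each such term contributes the left side of
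Lemma~\ref{bellman} to the drift. Before $T$ we have
$\Sigma_t\ge\lambda_0tI$, so the drift of $\Phi_t$ is at most
$C\eta^{-1}\lambda_0^{-2}t^{-2}d\langle N\rangle$.

By \eqref{phi}, inserting $O_i$ at the moment $t$ raises $\Phi_t$ by at
most $(1+\eta)Y_i$, where $Y_i=H_{\Sigma_t}1_{O_i}(Z_t)$. Put $Y_i=0$ if
$O_i$ is never inserted.

On the event $\{x_0\in K,\ T=0\}$, the point $\varphi(x_0)$ almost surely
lies in an inserted open set. Since $Z_t\to\varphi(x_0)$ and
$\Sigma_t\to0$, \eqref{phi} gives $\Phi_t\to1$ on this event. The process
$\Phi_t$ takes values in $[0,1]$, and $x_0$ has law $m$. Taking
expectations and using Fatou's lemma, we obtain
\begin{equation}\label{exp}
m(K)\le(1+\eta)\sum_i\Ex Y_i+\varepsilon(\rho).
\end{equation}

{\bf Step IV.} It remains to estimate $\Ex Y_i$. The inequalities
\eqref{good} hold at the moment $t$ of insertion. Hence
\[
Y_i\le C|O_i|\,t^{-k/2}(\det\bar A)^{-1/2}.
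\]
By \eqref{late}, the stages $l\ge1$ contribute at most
\[
\frac{C|O_i|\,m(U_i)}{\sqrt{\det\bar A}}\sum_{l\ge1}
\bigl(\tau r_i^22^{-l}\bigr)^{-k/2}\bigl(\tau\beta^{-2}2^{-l/2}\bigr)^{k+1}
\le\frac{C\tau\,|O_i|\,m(U_i)}{\beta^{2k+2}r_i^k\sqrt{\det\bar A}} .
\]
Stage $l=0$ has probability at most $m(U_i)$. So it contributes at most
$|O_i|$ times the first number in \eqref{Di}.

For the second number, let $t=t_{j_i}$, so that
$\delta_i\le\kappa\sqrt t$. The density at $y$ of the Gaussian law with
mean $Z_t$ and covariance $\Sigma_t$ is at most
$t^{-k/2}g^*((y-y')/\sqrt t)$ for every $y'\in B(\varphi(x_t),\delta_i)$.
Average over $y'$, and then integrate over $x_t\in U_i$ and $y\in O_i$.
The contribution of stage $0$ is at most
\[
\int_{O_i}dy\int_{\R^k}t^{-k/2}g^*\Bigl(\frac{y-y'}{\sqrt t}\Bigr)
\frac{m\bigl(U_i\cap\varphi^{-1}(B(y',\delta_i))\bigr)}{\omega_k\delta_i^k}\,dy'
\le(1+\eta)|O_i|D_i .
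\]
Substituting these bounds into \eqref{exp} gives \eqref{covineq}.
\end{proof}

\begin{rem}
If $|\varphi(K)|=0$, take a single set $F_1=K$ and an open set
$O_1\supset\varphi(K)$ of arbitrarily small measure. Then
\eqref{covineq} gives $m(K)=0$. This is the absolute continuity theorem
of \cite{DMR} in the present setting.
\end{rem}

\section{The Regular Set}

We return to Assumption~\ref{setting}, and recall that $\nu=h\mu$. We
call $\{\Jl>0\}$ the \emph{regular set}.

\begin{thm}\label{lower}
We have $h\ge c\Jl$ almost everywhere, and $h\ge\J$ almost everywhere on
the regular set.
\end{thm}

\begin{proof}
The essential supremum defining $\Jl$ is attained along a countable
family. So we may fix $\pi_1,\dots,\pi_k$, put $v_a=D_{\pi_a}\varphi$,
and work on the set where $v=|\det(v_1,\dots,v_k)|>0$. We must show that
$h\ge cv$ and $h\ge\J$ there.

{\bf Step I.} Up to a null set, $\{v>0\}$ is a countable union of compact
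sets $X_0$ on which the singular parts of the $m_{\pi_a}$ vanish and each
$w_{\pi_a}$ varies by a factor of at most $2$. Fix such a set $X_0$.
Multiplying the $\pi_a$ by constants, we may assume that
$1\le w_{\pi_a}\le2$ on $X_0$.

Restrict each fragment to $\gamma^{-1}(X_0)$, and discard it if this set
is empty. Embed $X_0$ isometrically in the Banach space $C(X_0)$. Extend
each fragment to $[0,1]$, affinely on the gaps of its domain and as a
constant near the ends. Add the distance from $t$ to the domain as an
extra coordinate. We obtain $1$-Lipschitz curves in the compact space
\[
\overline{\operatorname{conv}}\,X_0\times[0,1]
\]
with the maximum metric. They meet $X_0=X_0\times\{0\}$ only along the
original fragments.

Let $\pi$ be the image of $\sum_a\pi_a$ under this construction,
normalized to have mass one. Put $m=m_\pi$, let $\X$ be the support of
$m$, and extend $\varphi$ from $X_0$ as a Lipschitz mapping. Then
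Assumption~\ref{curves} holds. On $X_0$ we have $m=w\mu$, where $w$ is a
constant multiple of $\sum_aw_{\pi_a}$. By Jensen's inequality,
\begin{equation}\label{jensen}
A\ge\frac1{2k}\sum_av_av_a^T,\qquad\text{so}\qquad\sqrt{\det A}\ge cv>0
\quad\text{almost everywhere on }X_0 .
\end{equation}

{\bf Step II.} Fix $\eta\in(0,1]$. Split $X_0$, up to a null set, into
countably many Borel sets $F\subset\X$ on each of which
\[
\|A-\bar A\|<\kappa(\bar A,\eta),\qquad\det A\le2\det\bar A,\qquad
w_0\le w\le(1+\eta)w_0
\]
for some constants $\bar A>0$ and $w_0>0$. Apply
Property~\ref{density}(a), Property~\ref{density}(b) with $\sigma$ the
restriction of $m$ to $\X\setminus F$, and Egorov's theorem. They show
that $F$ is exhausted, up to a null set, by compact sets $K$ with
\[
\mu(S)\le C\zeta(S),\qquad m\bigl(B(x,3r(S))\setminus F\bigr)=o(\zeta(S))
\]
as $S\to x$, uniformly in $x\in K$. Compact subsets of $K$ have the same
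properties.

Take the cover \eqref{econ} of $K$, and apply Theorem~\ref{cover} with
$F_i=S_i\cap K$. Since $U_i\cap F\subset S_i^\beta$, every Borel set
$V\subset\R^k$ satisfies
\begin{equation}\label{transfer}
m\bigl(U_i\cap\varphi^{-1}(V)\bigr)\le
(1+\eta)w_0\,\mu\bigl(S_i^\beta\cap\varphi^{-1}(V)\bigr)+o(\zeta(S_i))
\end{equation}
as $\rho\to0$, uniformly in $i$ and $V$. In particular,
$m(U_i)\le Cw_0\zeta(S_i)$ for small $\rho$.

{\bf Step III.} Choose $\beta=\tau=1$ and the first number in
\eqref{Di}. Letting $\rho\to0$ in \eqref{covineq} and \eqref{econ}, we get
\[
w_0\mu(K)\le m(K)\le Cw_0(\det\bar A)^{-1/2}\nu(K).
\]
Thus $h\ge c\sqrt{\det\bar A}$ almost everywhere on $F$. By
\eqref{jensen}, $h\ge cv$.

{\bf Step IV.} Fix a rational $\theta>0$. Choose $\beta$ with
$q(\beta)\le1+\eta$. Then choose $\tau$ so small that the second term in
the parentheses in \eqref{covineq} is at most
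$\eta w_0\zeta(S_i)/r_i^k$. Put $\delta=\kappa\sqrt\tau/6$.

By Egorov's theorem, $F\cap\{\Theta<\theta\}$ is exhausted by compact
sets $K$ as in Step~II for which, in addition,
$\Theta_\delta(S)\le\theta$ for all sufficiently small cells meeting $K$.
Use the second number in \eqref{Di} with
$\delta_i=\delta\,r(S_i^\beta)\le3\delta r_i$. By \eqref{transfer},
\[
D_i\le(1+\eta)w_0\theta\,\frac{\zeta(S_i^\beta)}{r(S_i^\beta)^k}
+o\Bigl(\frac{\zeta(S_i)}{r_i^k}\Bigr)
\le\bigl((1+\eta)^2w_0\theta+o(1)\bigr)\frac{\zeta(S_i)}{r_i^k}.
\]
Letting $\rho\to0$, we obtain
$\mu(K)\le((1+\eta)^4\theta+\eta)\nu(K)$. Now let $\eta\to0$ along a
sequence. It follows that $h\ge1/\theta$ almost everywhere on
$X_0\cap\{\Theta<\theta\}$. Since $\theta$ is arbitrary,
$h\ge1/\Theta=\J$ almost everywhere on $X_0$.
\end{proof}

\section{The Degeneration Set}

We call $\{\Ju=0\}$ the \emph{degeneration set}. The following bounds
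hold on all of $X$. They show in particular that this set is
$\Ha^{-k}$-negligible on almost every level set.

\begin{thm}\label{upper}
We have $h\le\J\le C\Ju$ almost everywhere.
\end{thm}

\begin{proof}
{\bf Step I.} Suppose that $h\Theta>1$ on a set of positive measure. Then
there are numbers $a,a',\delta>0$ with $aa'>1$, an open set $U$ of finite
measure, and a Borel set $F\subset U$ of positive measure on which
\[
h>a,\qquad\limsup_{S\to x}\Theta_\delta(S)>a' .
\]
By Property~\ref{density}(b), $\mu(S\setminus F)=o(\zeta(S))$ as $S\to x$,
for almost every $x\in F$. So almost every point of $F$ lies in
arbitrarily small cells $S\subset U$ that contain a set
$E_S=S\cap\varphi^{-1}(B(y,\delta r(S)))$ with
\[
\nu(E_S)\ge a\mu(E_S\cap F)\ge aa'\omega_k\delta^k\zeta(S).
\]
On the other hand, the single cell $S$ covers every fiber of $E_S$. Hence
$\nu_\rho(E_S)\le\omega_k\delta^k\zeta(S)$ when $r(S)\le\rho$.

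Choose disjoint cells as in Property~\ref{density}(c), and let $E$ be the
union of their sets $E_S$. Since
$\nu_\rho(U)\le\nu_\rho(E)+\nu(U\setminus E)$, we have
\[
\nu(U)-\nu_\rho(U)\ge\nu(E)-\nu_\rho(E)\ge c(aa'-1)\omega_k\delta^k\mu(F).
\]
The left side tends to zero as $\rho\to0$, which is a contradiction.
Thus $h\le\J$.

{\bf Step II.} Let $S\to x$ and $r=r(S)$. Every limit of the quotients
$(\varphi(x')-\varphi(x))/d(x,x')$ as $x'\to x$ lies in $Q(x)$. So
$\varphi(S)$ lies in the $o(r)$-neighborhood of $\varphi(x)+2rQ(x)$. Let
$Q_\delta$ be the $2\delta$-neighborhood of $2Q(x)$. For small $r$, the
function
\[
y\longmapsto\mu\bigl(S\cap\varphi^{-1}(B(y,\delta r))\bigr)
\]
vanishes outside $\varphi(x)+rQ_\delta$, and its integral is
$\omega_k\delta^kr^k\mu(S)$. Therefore
$\Theta_\delta(S)\ge\mu(S)/(\zeta(S)|Q_\delta|)$. By
Property~\ref{density}(a), $\J(\varphi,x)\le C|Q_\delta|$ for almost
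every $x$. Finally, $|Q_\delta|\to2^k\Ju(\varphi,x)$ as $\delta\to0$.
\end{proof}

\section{The Coarea Formula}

\begin{thm}\label{general}
Under Assumption~\ref{setting}, every Borel set $E\subset X$ satisfies
\[
c\int_E\Jl\,d\mu\le\int_{\R^k}\Ha^{-k}\bigl(E\cap\varphi^{-1}(y)\bigr)\,dy
\le\int_E\J\,d\mu\le C\int_E\Ju\,d\mu .
\]
If $E\subset\{\Jl>0\}\cup\{\Ju=0\}$, then the identity \eqref{coarea}
holds.
\end{thm}

\begin{proof}
Combine Lemma~\ref{nu} with Theorems~\ref{lower} and~\ref{upper}.
\end{proof}

\begin{thm}[Coarea Formula]\label{main}
Let $(X,d,\mu)$ be a geodesic PI space or, more generally, a Lipschitz
differentiability space satisfying Assumption~\ref{setting}. For every
Lipschitz mapping $\varphi\colon X\to\R^k$ and every Borel function
$f\ge0$,
\[
\int_Xf(x)\,\J(\varphi,x)\,d\mu(x)
=\int_{\R^k}dy\int_{\varphi^{-1}(y)}f\,d\Ha^{-k}.
\]
For almost every $x$ in a chart $\chi$ we have
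\[
\J(\varphi,x)=\J(D\varphi(x)\circ\chi,x),\qquad
c\Ju(\varphi,x)\le\J(\varphi,x)\le C\Ju(\varphi,x).
\]
In particular, $\J(\varphi,x)>0$ exactly when $D\varphi(x)$ has rank $k$,
for almost every $x$.
\end{thm}

\begin{proof}
Apply Theorem~\ref{known} to $e\cdot\varphi$ for all $e\in\mathbb Q^k$.
We obtain countably many measures $\pi_n$ such that, for almost every
$x$, the set $Q(x)$ is the closed convex hull of the vectors
$\pm D_{\pi_n}\varphi(x)$. The volume of a symmetric convex set is at
most $C$ times the largest determinant of $k$ of its points. By
multilinearity, this largest determinant is the supremum of the
determinants of the vectors $D_{\pi_n}\varphi(x)$. Hence
$\Ju\le C\Jl$ almost everywhere.

Thus almost every point belongs to the regular set or to the
degeneration set. Theorems~\ref{lower} and~\ref{upper} give $h=\J$ and
$c\Ju\le\J\le C\Ju$ almost everywhere, and the formula follows. The
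expression through $D\varphi(x)$ is \eqref{germ}. Finally, uniqueness of
differentials means that $\Lip(e\cdot\varphi)(x)=0$ exactly when
$e\cdot D\varphi(x)=0$. So $\Ju>0$ exactly when $D\varphi(x)$ has rank
$k$.
\end{proof}

\begin{rem}
Every PI space is bi-Lipschitz equivalent to a geodesic one. So in any
PI space $\nu$ is comparable to $\Ju\mu$.

The proofs involve only small cells near a compact set, so it suffices
that the hypotheses hold locally. This covers every sub-Riemannian
manifold with a smooth volume, since it is locally doubling and locally
supports a Poincar\'e inequality \cite{HK}. There $\Lip g=|\nabla_Hg|$
almost everywhere, and hence
$\Ju=\omega_k\sqrt{\det(\langle\nabla_H\varphi_a,\nabla_H\varphi_b\rangle)}$.
\end{rem}

\begin{cor}
Let $\mathbb G$ be a Carnot group of Hausdorff dimension $s\ge k$ with a
homogeneous distance. For a homogeneous homomorphism
$\ell\colon\mathbb G\to\R^k$, let $C_k(\ell)$ be the constant for which
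\[
\int_{\R^k}\Ha^{s-k}(E\cap\ell^{-1}(y))\,dy=C_k(\ell)\,\Ha^s(E)
\]
for all Borel sets $E$. If $\varphi\colon\mathbb G\to\R^k$ is Lipschitz
with Pansu differential $D\varphi$, then
\[
\int_EC_k(D\varphi(x))\,d\Ha^s(x)
=\int_{\R^k}\Ha^{s-k}\bigl(E\cap\varphi^{-1}(y)\bigr)\,dy .
\]
The same holds for the spherical Hausdorff measures.
\end{cor}

\begin{proof}
By Pansu's theorem \cite{Pa}, $\mathbb G$ is a Lipschitz
differentiability space. By left invariance, $\J(\ell,x)$ does not depend
on $x$. Theorem~\ref{main} in case (H), applied to $\ell$, identifies
this constant with $C_k(\ell)$. Now apply the same theorem to $\varphi$.
For the spherical measures use case (D), which applies by homogeneity.
\end{proof}

\end{document}
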